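\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\I}{\mathcal I}
\newcommand{\El}{\mathcal L}
\newcommand{\ca}{\curvearrowright}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\EL}{\operatorname{EL}}

\title{One Kazhdan group whose rigid free actions realize\\ every countable fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

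\begin{document}
\maketitle

\begin{abstract}
We construct a finitely presented icc property (T) group $G$ with the following feature. For every countable subgroup $F\leqslant\mathbb R_+$ there is a free ergodic probability measure preserving action $G\ca X$ such that the factor $L^\infty(X)\rtimes G$ has property (T), and both this factor and the orbit equivalence relation have fundamental group exactly $F$. The group $G$ is the product of one of Valette's affine groups with two hyperbolic groups. Thus Connes' countability theorem is sharp even among the crossed products of a single group. This answers questions of Popa and Vaes and of Suzuki.
\end{abstract}

\section{Introduction}

The fundamental group $\F(\M)$ of a II$_1$ factor $\M$, introduced by Murray and von Neumann \cite{MvN43}, consists of those $t>0$ for which the amplification $\M^t$ is isomorphic to $\M$. The same definition gives the fundamental group $\F(\R)$ of an ergodic probability measure preserving (pmp) equivalence relation. The first restriction on this invariant came from property (T): it is countable for the factor of an icc Kazhdan group \cite{Co80}, and more generally for every property (T) factor in the sense of \cite{CJ85}. Computing it in the presence of property (T) is a problem raised by Connes \cite{Co94} and emphasized by Popa \cite{Po13}.

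Deformation/rigidity theory produced factors with trivial fundamental group \cite{Po01}, and then factors with any prescribed countable fundamental group \cite{Po03}. None of these has property (T). The first computations for property (T) factors are due to Chifan, Das, Houdayer and Khan \cite{CDHK20}, and they give the trivial group. So do the later computations for wreath-like products \cite{CIOS23,CDI22} and the results announced for lattices in \cite{OAI26}. Very recently Suzuki \cite{Su26} found, for each positive rational number, a property (T) factor whose fundamental group contains it. He asked whether such a fundamental group can contain an irrational number, and whether it can be infinitely generated.

A finer problem is to fix the Kazhdan group and let its action vary. If $G$ is icc with property (T), then for every free ergodic pmp action of $G$ both the crossed product and the orbit relation have countable fundamental group (see \cite{GG88,PV08}). Popa and Vaes showed that actions of $\mathbb Z^n\rtimes \mathrm{SL}_n(\mathbb Z)$, $n\geq3$, realize every subgroup of $\mathbb Q_+$ generated by primes \cite[Theorem 1.3]{PV08}. They asked whether irrational numbers can occur for some icc Kazhdan group, and whether the union of all fundamental groups arising from one such group must be countable.

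Our main result settles these four questions at once. A single group is enough, and its crossed products can be chosen to have property (T).

\begin{thma}
There is a finitely presented icc property (T) group $G$ such that, for every countable subgroup $F\leqslant\mathbb R_+$, there is a free ergodic pmp action $G\ca X$ with the following properties:
\begin{itemize}
\item[(i)] the II$_1$ factor $\M=L^\infty(X)\rtimes G$ has property (T); in particular the action is rigid in the sense of \cite{Po01};
\item[(ii)] $\F(\M)=\F(\R(G\ca X))=F$.
\end{itemize}
\end{thma}

The group is $G=\Gamma\times W\times W$. Here $\Gamma=\mathbb Z^{4(n+1)}\rtimes\Lambda$, with $\Lambda$ a torsion free lattice in $\Sp(n,1)$, has finite index in one of the groups of Valette \cite{Va04} that were shown in \cite{CDHK20} to have factors with trivial fundamental group. The group $W$ is hyperbolic and comes from a Rips construction. The first half of the proof concerns $\Gamma$ alone.

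\begin{thmb}
For every countable subgroup $F\leqslant\mathbb R_+$ there is a free ergodic pmp action $\Gamma\ca Z$ such that $\F(L^\infty(Z)\rtimes\Gamma)=\F(\R(\Gamma\ca Z))=F$.
\end{thmb}

A point of $Z$ is a countable family of randomly translated lattices in $\mathbb R^{4(n+1)}$, whose covolumes run through $F$. Dilations permute the lattices, and this gives the inclusion of $F$ in the fundamental group. To exclude other symmetries, each lattice point carries a random label. An automorphism must then permute the stabilizers of lattice points, and $\ell^2$-Betti numbers determine the size of these stabilizers.

The labels prevent the factors in Theorem B from having property (T). The second half of the proof repairs this. To each $z\in Z$ we attach a cyclic module over the free algebra $\mathsf R=\mathbb F_2\langle\mathsf x,\mathsf y,\mathsf d\rangle$. The ring acts by operators that read the configuration $z$ but commute with all translations and dilations. The elementary group $\EL_3(\mathsf R)$ then makes the whole extended space rigid without destroying any dilation. Replacing $\EL_3(\mathsf R)$ by two copies of a hyperbolic cover makes the action free and keeps the fundamental group computable.

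Together with the countability results above, Theorem A gives a complete description.

\begin{corc}
For a subgroup $F\leqslant\mathbb R_+$ the following are equivalent:
\begin{itemize}
\item[(a)] $F$ is countable;
\item[(b)] $F=\F(L^\infty(X)\rtimes G)$ for some free ergodic pmp action of $G$;
\item[(c)] $F=\F(L^\infty(X)\rtimes G)$ for some such action whose crossed product has property (T).
\end{itemize}
\end{corc}

Several ideas are borrowed. Combining a compact action with a Bernoulli action to compute a fundamental group goes back to \cite{PV08}, and explicit relations with prescribed fundamental group, for varying groups, appear in \cite{De10}. The deformation argument of Section 4 is Popa's \cite{Po03}. The combination of Cartan rigidity \cite{PV12} with $\ell^2$-Betti numbers \cite{Ga02} is the one used for Valette's groups in \cite{CDHK20}. The theorems of Kassabov \cite{Ka07} and Ershov--Jaikin-Zapirain \cite{EJ10} are also the source of property (T) in \cite{Su26,CDI26}, where the rings and modules are fixed rather than random.

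We do not settle the problem in its original form, namely whether $\F(\El(H))=\{1\}$ for every icc Kazhdan group $H$. The factors in Theorem A are generated by Kazhdan groups of unitaries, but the trace does not restrict to the regular character of these groups.

\section{Preliminaries}

\subsection{Notations and Terminology}

All von Neumann algebras have separable predual. Finite traces are denoted by $\tau$, semifinite ones by $\Tr$, and trace preserving conditional expectations by $E_\Q$. A subalgebra $\Pp$ need not be unital, and its unit is written $1_\Pp$. We call $\Pp\subseteq\N$ \emph{irreducible} if $\Pp'\cap1_\Pp\N1_\Pp=\mathbb C1_\Pp$. If $\N$ is a II$_\infty$ factor and $p\in\N$ is a nonzero finite projection, then $\F(p\N p)$ is the group of scalars $\operatorname{mod}(\theta)$ by which automorphisms $\theta$ of $\N$ scale the trace. For an ergodic pmp relation we have $\F(\R)\subseteq\F(\El(\R))$.

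A II$_1$ factor generated by a homomorphic image of a Kazhdan group has property (T). Indeed, an almost central vector in a bimodule is almost invariant under conjugation by the group, and an invariant vector is central (compare \cite[Theorem 2]{CJ85}).

We use Gaboriau's theorem in the following form.

\begin{theorem}[\cite{Ga02}]\label{gab}
Let $H$ be a group with $0<\beta_k^{(2)}(H)<\infty$ for some $k$. Let $\R_i$ be the orbit relation of a free ergodic pmp action $H\ca(X_i,m_i)$, for $i=1,2$. If $U_i\subseteq X_i$ are non-null and $\R_1|_{U_1}\cong\R_2|_{U_2}$, then $m_1(U_1)=m_2(U_2)$.
\end{theorem}

\subsection{Popa's Intertwining Techniques}

Let $\Pp,\Q$ be subalgebras of a semifinite algebra $\N$ whose units have finite trace. By \cite[Theorem 2.1 and Corollary 2.3]{Po03}, applied in a finite corner, the following are equivalent:
\begin{enumerate}
\item there are projections $p\in\Pp$, $q\in\Q$, a unital $*$-homomorphism $\psi:p\Pp p\to q\Q q$ and a partial isometry $0\ne v\in p\N q$ with $av=v\psi(a)$ for all $a\in p\Pp p$;
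\item for some, or equivalently any, group of unitaries generating $\Pp$, there is no sequence $u_n$ in that group such that $\|E_\Q(x^*u_ny)\|_2\to0$ for all $x,y\in1_\Pp\N1_\Q$.
\end{enumerate}
In this case we write $\Pp\prec_\N\Q$. If $\Q$ is a II$_\infty$ subfactor on which $\Tr$ is semifinite, $\Pp\prec_\N\Q$ refers to any nonzero finite corner of $\Q$. If in addition $\Pp$ is a factor, we may take $p=1_\Pp$ in (1), with $q$ a finite projection of $\Q$. We need the following known facts.

\begin{itemize}
\item[(I1)] If $\Pp\not\prec_\N\Q_j$ for countably many $\Q_j$, a single sequence $u_n$ as in (2) works for all $j$ \cite[Remark 3.3]{Va07}.
\item[(I2)] If $\Pp\prec_\N\Q$, then $\Q'\cap1_\Q\N1_\Q\prec_\N\Pp'\cap1_\Pp\N1_\Pp$ \cite[Lemma 3.5]{Va07}.
\item[(I3)] In (1) we may take $q$ to be the support of $E_\Q(v^*v)$. Then $\psi(p\Pp p)\prec_\Q\Q_0$ implies $\Pp\prec_\N\Q_0$, for any $\Q_0\subseteq\Q$ \cite[Remark 3.8]{Va07}.
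\item[(I4)] Two Cartan subalgebras of a II$_1$ factor, one of which intertwines into the other, are unitarily conjugate \cite[Theorem A.1]{Po01}.
\item[(I5)] Let $\Pp,\Q$ be unital, regular, irreducible subfactors of a II$_1$ factor, whose normalizers modulo $\mathscr U(\Pp)$, respectively $\mathscr U(\Q)$, are icc. If $\Pp\prec\Q$ and $\Q\prec\Pp$, then they are unitarily conjugate \cite[Lemma 8.4]{IPP05}.
\end{itemize}

The next statement is a standard consequence of the Popa--Vaes dichotomy.

\begin{proposition}\label{pv}
Let $H_1,\dots,H_k$ be non-amenable, weakly amenable, bi-exact groups, and let $\M=\N\rtimes(H_1\times\dots\times H_k)$ be a II$_1$ factor. If $\Pp\subseteq p\M p$ is amenable and regular, then $\Pp\prec_\M\N$.
\end{proposition}

\begin{proof}
Write $\M=\M_i\rtimes H_i$. By \cite[Theorem 1.4]{PV12}, either $\Pp\prec_\M\M_i$ or the algebra generated by the normalizer of $\Pp$ is amenable relative to $\M_i$. The second alternative would make $H_i$ amenable. Since $\Pp$ is regular in a factor, the intertwining holds for every nonzero corner $\Pp p'$ with $p'\in\Pp'\cap p\M p$ \cite[Lemma 2.4]{DHI16}. The algebras $\M_i$ are regular and form commuting squares, so $\Pp\prec_\M\bigcap_i\M_i=\N$ by \cite[Lemma 2.8]{DHI16}.
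\end{proof}

\section{Two Distinguished Classes of Actions}

\subsection{The acting groups}\label{groups}

Fix $n\geq2$ and put $d=4(n+1)$. Let $V=\mathbb H^{n+1}$ and $L=\mathbb H_{\mathbb Z}^{n+1}\cong\mathbb Z^d$, a self-dual lattice for the standard inner product. Let $\Lambda$ be a torsion free finite index subgroup of $\Sp(n,1)_{\mathbb Z}$, and set $\Gamma=L\rtimes\Lambda$. Right multiplication by $s\in\mathbb C^\times$ commutes with $\Lambda$ and has real determinant $|s|^d$. We record three facts.

\begin{itemize}
\item[(V1)] $\Gamma$ is finitely presented, icc, and has property (T) \cite{Va04,CDHK20}. Hence $L^k\rtimes\Lambda$ has property (T) for every $k$. The $\Lambda$-module $L$ is isomorphic to its dual, via the Hermitian form.
\item[(V2)] $\Lambda$ preserves no nonzero finite measure on $V\setminus\{0\}$. This follows from Borel density and Furstenberg's lemma \cite[Section 3.2]{Zi84}, as $\Sp(n,1)$ is simple, non-compact and irreducible on $V$.
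\item[(V3)] $\Lambda$ is weakly amenable and bi-exact, and $0<\beta^{(2)}_{2n}(\Lambda)<\infty$ \cite{Bo85}. Every free ergodic pmp action of $\Lambda$ has a unique Cartan subalgebra up to unitary conjugacy \cite{PV12}. By Theorem \ref{gab}, its crossed product therefore has trivial fundamental group.
\end{itemize}

Next let $\mathsf R=\mathbb F_2\langle\mathsf x,\mathsf y,\mathsf d\rangle$ be the free unital algebra. The group $\EL_3(\mathsf R)$ has property (T) \cite{EJ10}, and the pair $(\mathsf R^3\rtimes\EL_3(\mathsf R),\mathsf R^3)$ has relative property (T) \cite{Ka07}. By \cite[Theorem 6.7]{Sh00}, $\EL_3(\mathsf R)$ is a quotient of a finitely presented Kazhdan group $Q$. By \cite[Theorem 1.1]{OW07}, $Q$ is the quotient of a group $W$ with a finite graphical $1/6$ presentation by a normal Kazhdan subgroup. Such a group is torsion free, hyperbolic, and has a finite two-dimensional classifying space \cite{Ol06}. Thus $W$ has property (T), and we fix a surjection
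\[
\pi:W\to\EL_3(\mathsf R).
\]
As $b_1(W)=0$, we have $\chi(W)\geq1$, so $0<\beta_2^{(2)}(W)<\infty$. By the K\"unneth formula, $\mathbf W=W\times W$ satisfies $0<\beta_4^{(2)}(\mathbf W)<\infty$. Being hyperbolic, $W$ is weakly amenable and bi-exact (see \cite{PV12}). Finally put
\[
G=\Gamma\times\mathbf W .
\]
This is a finitely presented icc property (T) group, and it does not depend on $F$.

\begin{lemma}\label{aut}
Every automorphism of $\Lambda\times\mathbf W$ preserves $\mathbf W$.
\end{lemma}

\begin{proof}
In both $\Lambda$ and $W$, a nontrivial normal subgroup has trivial centralizer. Given an automorphism, project the images of the three direct factors to a fixed factor. We obtain commuting normal subgroups that generate it, so exactly one of them is nontrivial. By injectivity, each factor has a nontrivial projection somewhere. Hence the three factors are permuted. Finally $\Lambda\not\cong W$, because $\beta_{2n}^{(2)}(\Lambda)\neq0$ and $2n>2$.
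\end{proof}

\subsection{Labelled lattices}\label{lattices}

From now on, fix a countable subgroup $F\leqslant\mathbb R_+$. We first choose dilations in general position.

\begin{lemma}\label{generic}
There is a countable subgroup $S\leqslant\mathbb C^\times$, containing infinitely many elements of modulus one, such that $\{|s|^d:s\in S\}=F$ and
\begin{equation}\label{indep}
\sum_s\xi_s\,s\neq0,\qquad\sum_s\xi_s\,\bar s^{-1}\neq0
\end{equation}
for every nonzero finitely supported family $(\xi_s)_{s\in S}$ in $L$.
\end{lemma}

\begin{proof}
For a character $\chi$ of the torsion free group $F\times\mathbb Z$, put $\rho(t,k)=t^{1/d}\chi(t,k)$. Fix a nonzero finitely supported family $(\xi_a)_{a\in F\times\mathbb Z}$ in $L$. Both $\sum\xi_a\rho(a)$ and $\sum\xi_a\overline{\rho(a)}^{\,-1}$ are nonzero $V$-valued trigonometric polynomials in $\chi$. They factor through a finite dimensional torus, so they vanish only on a null set. Choose $\chi$ outside these countably many null sets. Then $\rho$ is injective, and its image $S$ has the required properties.
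\end{proof}

For $k\in\{0,1,2\}$, let $Z^k$ be the space of \emph{configurations} $z=(z_s,\ell_s)_{s\in S}$. Here $z_s\subset V$ is a coset of the lattice $Ls$, and $\ell_s:z_s\to\mathbb R^k$ is a labelling. Let $\mathbb A$ be the group of affine maps
\[
v\mapsto(\lambda v)s+b\qquad(\lambda\in\Lambda,\ s\in S,\ b\in V),
\]
and let $\mathbb G=V\rtimes\Lambda$ be the normal subgroup where $s=1$. The group $\mathbb A$ acts on $Z^k$ by moving points together with their labels. The dilation by $s'$ turns the lattice of index $s$ into the lattice of index $ss'$.

Put $Z^k_s=\{z:0\in z_s\}$. We give it the probability measure $\mu_s$ for which the other cosets $z_{s'}$ are independent and uniform, and the labels are independent standard Gaussian vectors. The group $Ls\rtimes\Lambda$ preserves $\mu_s$. The dilation by $s'$ carries $(Z_s^k,\mu_s)$ onto $(Z^k_{ss'},\mu_{ss'})$.

\begin{lemma}\label{ergodic}
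The action $\Gamma\ca Z_1^k$ is essentially free, and its restriction to $L$ is ergodic. The action $\Lambda\ca Z^0_1$ is ergodic.
\end{lemma}

\begin{proof}
We have $Z_1^0=\prod_{s\ne1}V/Ls$, with dual group $\bigoplus_{s\neq1}L\bar s^{-1}$. By the second condition in \eqref{indep}, no nontrivial character is trivial on $L$, so $L$ acts ergodically. By (V2), nontrivial characters have infinite $\Lambda$-orbits, so $\Lambda$ acts ergodically.

An element of $\Gamma$ with nontrivial linear part has a null fixed set in each torus. A nonzero element of $L$ translates each torus nontrivially, by the first condition in \eqref{indep}. This proves freeness. Finally, large translations move any finite set of lattice points far away. Hence $L\ca Z_1^k$ is mixing relative to $Z_1^0$, and so it is ergodic.
\end{proof}

Let $\Omega^k=\bigsqcup_sZ_s^k$, with the measure $\nu=\sum_s|s|^{-d}\mu_s$. Let $\R^k$ be the restriction to $\Omega^k$ of the orbit relation of $\mathbb G$. It is generated by $\Lambda$ and by the translations $z\mapsto z-v$ that move the origin to a lattice point $v$.

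The measure $\nu$ is $\R^k$-invariant. Indeed, for $s\ne s'$ consider the pairs $(z,v)$ with $z\in Z_s^k$ and $v\in z_{s'}$. On these pairs, $\nu$ times counting measure equals $|s|^{-d}|s'|^{-d}\,dv$ times the law of the remaining data. This expression is symmetric under $(z,v)\mapsto(z-v,-v)$.

Set $\N_k=\El(\R^k)$ and $p_s=1_{Z_s^k}$. Then $\N_k$ is a II$_\infty$ factor, with
\[
\Tr(p_s)=|s|^{-d},\qquad p_1\N_kp_1=L^\infty(Z_1^k)\rtimes\Gamma .
\]
Forgetting the last coordinate of the labels gives trace preserving inclusions $\N_0\subset\N_1\subset\N_2$. The dilation by $s$ is an automorphism of $\R^k$ that scales $\nu$ by $|s|^{-d}$. Therefore
\begin{equation}\label{lower}
F\subseteq\F(\R(\Gamma\ca Z_1^k)).
\end{equation}
The stabilizers of lattice points give the subalgebras
\[
\B_s^k=L^\infty(Z^k_s)\rtimes\Lambda\subseteq p_s\N_kp_s,\qquad\B_s:=\B_s^0 .
\]
The $\B_s$ are mutually isomorphic II$_1$ factors, and $\F(\B_s)=\{1\}$ by (V3). The action in Theorem B is $\Gamma\ca Z:=Z_1^1$.

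\subsection{A rigid extension}\label{extension}

For $z\in Z^1$ consider the countable set
\[
J_z=\{a\in\mathbb A:az\in Z\}.
\]
Every $b\in\mathbb A$ gives a bijection $J_z\to J_{bz}$, $a\mapsto ab^{-1}$, which we call \emph{transport}. Choose Borel maps $a_j:Z\to\mathbb A$, $j\in\mathbb N$, such that $\{a_j(z):j\in\mathbb N\}=J_z$ for all $z\in Z$. We include among them the constant maps with values in $\Gamma$. Choose also a countable family $\mathscr E$ of Borel sets separating the points of $Z$.

On the vector space $\mathbb F_2[J_z\times W]$, consider the linear operators
\begin{equation}\label{ops}
\delta_{a,w}\mapsto\delta_{a_j(az)a,\,w},\qquad
\delta_{a,w}\mapsto1_E(az)\,\delta_{a,w},\qquad
\delta_{a,w}\mapsto\delta_{a,wh},
\end{equation}
for $j\in\mathbb N$, $E\in\mathscr E$ and $h\in W$. Enumerate them as $T_0,T_1,\dots$, independently of $z$. They commute with transport, since they depend on $(a,z)$ only through $az$. We make
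\[
K_z=\mathbb F_2[J_z\times W]\otimes\mathbb F_2^{(\mathbb N)}
\]
a left $\mathsf R$-module by the rules
\[
\mathsf x(m\otimes e_i)=m\otimes e_{i+1},\qquad
\mathsf y(m\otimes e_i)=m\otimes e_{i-1},\qquad
\mathsf d(m\otimes e_i)=T_im\otimes e_i,
\]
where $e_{-1}=0$. Note that
\begin{equation}\label{decode}
\mathsf x^j\mathsf y^i\mathsf d\,\mathsf x^i(m\otimes e_0)=T_im\otimes e_j.
\end{equation}
Let $\kappa(w)$ be left translation in the $W$-coordinate. It commutes with $\mathsf R$ and with transport. The group $\mathbf W$ acts on $K_z^3\oplus K_z^3$ by
\[
(w_1,w_2)\cdot(m,m')=\big(\pi(w_1)\kappa(w_2)m,\ \kappa(w_1)\pi(w_2)m'\big).
\]

Let $X_z$ be the compact dual of $K_z^3\oplus K_z^3$, with its Haar measure. These groups form a Borel bundle over $Z^1$. The group $\mathbb A\times\mathbf W$ acts on this bundle and preserves the measures on the fibres. Let $X$ be the part of the bundle lying over $Z$, with the resulting probability measure. Then $G\ca X$ is pmp, and it is the action in Theorem A.

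\begin{lemma}\label{free}
The action $G\ca X$ is essentially free, and $L$ acts ergodically on $X$. For every $z$, the action $\mathbf W\ca X_z$ is essentially free and ergodic. Moreover $F\subseteq\F(\R(G\ca X))$.
\end{lemma}

\begin{proof}
Let $(w_1,w_2)\ne e$. By symmetry assume that $w_2\ne e$, and put $h=\pi(w_1)\kappa(w_2)$, acting on $K_z^3$. Suppose that $h-1$ has finite image. This image is invariant under $\kappa(w_2)$, which has no nonzero finite orbit, so $h=1$. Then $\kappa(w_2)=\pi(w_1)^{-1}$ commutes with $\kappa(W)$, which is impossible because $W$ has trivial center. So $h-1$ has infinite image, and the fixed set of $(w_1,w_2)$ in $X_z$ is null. Since $\Gamma$ acts freely on $Z$, the action of $G$ is free.

Every nonzero element of $K_z^3\oplus K_z^3$ has an infinite orbit under one of the two copies of $W$. Hence $\mathbf W\ca X_z$ is ergodic.

A Borel section $m=(m_z)_z$ of $K_z^3\oplus K_z^3$ defines a function $\chi_m(z,x)=x(m_z)\in\{\pm1\}$ on $X$. Outside a set of $z$ of small measure, the elements of $\mathbb A$ occurring in the support of $m_z$ lie in a fixed compact set. So, for two nowhere vanishing sections $m,m'$, the measure of the set where the transport of $m$ by $b\in L$ agrees with $m'$ tends to $0$ as $b\to\infty$. Thus $L\ca X$ is mixing relative to $Z$, and it is ergodic by Lemma \ref{ergodic}.

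Finally, consider the part of the bundle over $\Omega^1$, with the orbit relation of $\mathbb G\times\mathbf W$. This relation is ergodic and measure preserving, and its restriction to $X$ is $\R(G\ca X)$. The dilation by $s$ normalizes it and scales the measure by $|s|^{-d}$. This gives the last assertion.
\end{proof}

Put $\A=L^\infty(X)$ and $\M=\A\rtimes G$, and let $\delta=\delta_{e,e}\otimes e_0$, which lies in $K_z$ for every $z\in Z$. Let
\[
\mathcal C=\{\chi_m:m\in(\mathsf R\delta)^3\oplus(\mathsf R\delta)^3\}\subset\mathscr U(\A).
\]
Here an element $r\delta$ with $r\in\mathsf R$ is viewed as the section $z\mapsto r\delta\in K_z$. Then $\mathcal C$ is a countable abelian group.

\begin{proposition}\label{rigid}
The group $\mathcal C$ is $G$-invariant and generates $\A$. The pair $(\mathcal C\rtimes\mathbf W,\mathcal C)$ has relative property (T), and $\M$ has property (T).
\end{proposition}

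\begin{proof}
Clearly $\mathcal C$ is invariant under the operators $\pi(w)$. For $w\in W$ we have $\kappa(w)\delta=\delta_{e,w}\otimes e_0$. For $\gamma\in\Gamma$, the transport of the section $\delta$ by $\gamma$ is $\delta_{\gamma^{-1},e}\otimes e_0$. Both sections belong to $\mathsf R\delta$, by \eqref{ops} and \eqref{decode}. Since $\kappa$ and transport commute with $\mathsf R$, the group $\mathcal C$ is $G$-invariant.

For $E\in\mathscr E$ and $w\in W$, place the section $1_E(z)\,\delta_{e,w}\otimes e_0\in\mathsf R\delta$ in the first coordinate. As $w$ varies, the corresponding elements of $\mathcal C$ equal $1$ off $E$ and are independent uniform signs over $E$. Their averages converge in $L^2$ to $1-1_E$. Hence $L^\infty(Z)\subseteq\mathcal C''$. Also, $\mathsf R\delta$ contains all the sections $\delta_{a_j(z),w}\otimes e_i$, and these span $K_z$ for every $z$. Therefore $\mathcal C''=\A$.

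Write $\mathcal C=\mathcal C_1\mathcal C_2$, according to the two summands. Each $\mathcal C_i$ is a quotient of $\mathsf R^3$, equivariantly for the $i$-th copy of $W$, which acts through $\pi$. By Kassabov's theorem, each $\mathcal C_i$ has relative property (T) in $\mathcal C\rtimes\mathbf W$, and hence so does $\mathcal C$. As $G$ has property (T), so does $\mathcal C\rtimes G$. The image of this group generates $\M$.
\end{proof}

\section{Fundamental Group of Factors Arising from Labelled Lattices}

In this section we prove Theorem B. We show first that automorphisms of $\N_1$ preserve $\N_0$ up to unitary conjugacy, and then that they permute corners of the algebras $\B_s$. We begin with two mixing lemmas.

\begin{lemma}\label{mix}
Let $k\in\{0,1\}$, and let $q,q'\in\N_k$ be finite projections. Let $\Q\subseteq q\N_kq$ satisfy $\Q\not\prec_{\N_k}\B^k_s$ for all $s\in S$. Suppose that $\psi:\Q\to q'\N_kq'$ is a unital $*$-homomorphism, and that $x\in q\N_{k+1}q'$ satisfies $ax=x\psi(a)$ for all $a\in\Q$. Then $x\in\N_k$.
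\end{lemma}

\begin{proof}
Write $E=E_{\N_k}$, and let $\ell$ denote the last coordinate of the labels. Call a function on $\Omega^{k+1}$ \emph{elementary} if it has the form
\[
f(z)=1_U(z)\prod_{j=1}^rh_j\big(\ell(v_j(z))\big),\qquad r\geq1.
\]
Here $U\subset\Omega^0$ has finite measure, and the $h_j$ are bounded with Gaussian mean zero. The $v_j(z)$ are distinct lattice points, chosen measurably on $U$ so that each map $z\mapsto z-v_j(z)$ is injective with values in a single $Z^0_{s_j}$. These maps define partial isometries $w_j\in\N_0$. The span of the sets $\N_kf$ is $\|\cdot\|_2$-dense in $\N_{k+1}\ominus\N_k$, and so is the span of the sets $f\N_k$.

Let $f,f'$ be elementary and $u\in\N_k$. The kernel of $E(fuf')$ is the kernel of $u$ multiplied by a bounded function on $\R^k$. By independence of the labels, this function vanishes at $(gz',z')$ unless $g$ carries $v'_1(z')$ to one of the points $v_j(gz')$. An element of $\mathbb G$ fixing the origin belongs to $\Lambda$, so
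\[
\|E(fuf')\|_2\leq\|f\|_\infty\|f'\|_\infty\sum_j\|E_{\B^k_{s_j}}(w_ju\,w_1'^*)\|_2 .
\]
Take a sequence $u_n\in\mathscr U(\Q)$ given by (I1) for the algebras $\B_s^k$. By the inequality above and by approximation, $x_0=x-E(x)$ satisfies $\|E(x_0^*u_nx_0)\|_2\to0$. On the other hand $u_nx_0=x_0\psi(u_n)$, so this norm is constantly equal to $\|E(x_0^*x_0)\|_2$. Hence $x_0=0$.
\end{proof}

The hypothesis of Lemma \ref{mix} holds automatically for irreducible subfactors of $\N_1$:
\begin{equation}\label{irr}
\text{if $\Q\subseteq\N_1$ is irreducible and $\Tr(1_\Q)<\infty$, then $\Q\not\prec_{\N_1}\B_s^1$ for all $s$.}
\end{equation}
This follows from (I2), because the label at the origin generates a diffuse unital subalgebra of the center of $\B_s^1$.

For II$_1$ subfactors $\Pp,\Q\subseteq\N_0$ whose units have finite trace, put
\[
\I(\Pp,\Q)=\Big\{x\in1_\Pp\N_01_\Q:\ \Pp x\subseteq\sum_{j=1}^mx_j\Q\text{ for finitely many }x_j\in\N_0\Big\}.
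\]
This is a $\Pp$-$\Q$ bimodule, and it is nonzero when $\Pp\prec_{\N_0}\Q$. We have $\I(\Pp,\Q)\,\I(\Q,\Q')\subseteq\I(\Pp,\Q')$ for any third such subfactor $\Q'$.

\begin{lemma}\label{malnormal}
We have $\I(\B_s,\B_s)=\B_s$, and $\I(\B_s,\B_{s'})=0$ for $s\ne s'$. In particular, each $\B_s$ is irreducible in $\N_0$.
\end{lemma}

\begin{proof}
For a pair $(gz',z')\in\R^0$ with $z'\in Z^0_{s'}$ and $gz'\in Z_s^0$, call $g(0)\in V$ its \emph{displacement}. Left multiplication by $u_\lambda$ multiplies displacements by $\lambda$. The pairs of displacement zero form a null set if $s\neq s'$, and they support exactly $\B_s$ if $s=s'$. Let $m$ be Lebesgue measure on $V\setminus\{0\}$ if $s\ne s'$, and counting measure on $Ls\setminus\{0\}$ if $s=s'$.

By (V2), the representation of $\Lambda$ on $L^2(m)$ has no nonzero finite dimensional subrepresentation. So there is a sequence $\lambda_n\in\Lambda$ with $m(K\cap\lambda_n^{-1}K)\to0$ for every compact set $K\subset V\setminus\{0\}$.

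Suppose that $x,y\in p_s\N_0p_{s'}$ are supported on finitely many graphs of partial transformations, with all displacements in $K$. Only the part of $x$ with displacement in $K\cap\lambda^{-1}K$ contributes to $E_{\B_{s'}}(y^*u_\lambda x)$. Hence
\[
\|E_{\B_{s'}}(y^*u_\lambda x)\|_2^2\leq C_{x,y}\,m(K\cap\lambda^{-1}K).
\]
By approximation, $\|E_{\B_{s'}}(\xi^*u_{\lambda_n}x)\|_2\to0$ for every $x\in p_s\N_0p_{s'}$ and $\xi\in p_sL^2(\N_0)p_{s'}$ that are supported on nonzero displacements.

Now let $x\in\I(\B_s,\B_{s'})$, and let $x_0$ be its part with nonzero displacement. All the vectors $u_\lambda x_0$ lie in one finitely generated right $\B_{s'}$-module, supported on nonzero displacements. If $\xi_1,\dots,\xi_l$ is an orthonormal basis of this module over $\B_{s'}$, then
\[
\|x_0\|_2^2=\sum_i\|E_{\B_{s'}}(\xi_i^*u_{\lambda_n}x_0)\|_2^2\longrightarrow0 .
\]
So $x_0=0$.
\end{proof}

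The next lemma is Popa's malleability argument \cite{Po03}, in our setting.

\begin{lemma}\label{malleable}
Let $\Q\subseteq\N_1$ be an irreducible subfactor with $\Tr(1_\Q)<\infty$. Assume that $\Q$ is generated by a group of unitaries which, modulo scalars, has property (T). Then $\Q\prec_{\N_1}\N_0$.
\end{lemma}

\begin{proof}
After a unitary conjugation we may assume that $q=1_\Q\in\N_0$. Rotating all labels in $\mathbb R^2$ by the angle $r$ gives a continuous flow of trace preserving automorphisms $\alpha_r$ of $\N_2$. Changing the sign of the second coordinate gives an automorphism $\beta$. The flow fixes $\N_0$ pointwise, $\beta$ fixes $\N_1$ pointwise, and $\beta\alpha_r=\alpha_{-r}\beta$. By \eqref{irr} and Lemma \ref{mix}, we have $\Q'\cap q\N_2q=\mathbb Cq$.

Apply property (T) to the representation $\xi\mapsto\alpha_r(u)\xi u^*$ on $L^2(q\N_2q)$, with $r=2^{-l}\pi$ and $l$ large. The vector $q$ is almost invariant, so there is a nonzero invariant vector. Its polar part $y$ satisfies $\alpha_r(a)y=ya$ for all $a\in\Q$. By irreducibility, $y$ is a unitary of $q\N_2q$. Applying $\beta$, we find that the unitary $\alpha_r(y\beta(y)^*)$ implements $\alpha_{2r}$ on $\Q$. Iterating, we obtain a unitary $y\in q\N_2q$ with
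\[
y\Q y^*\subseteq\widetilde\N_1:=\alpha_{\pi/2}(\N_1).
\]
The algebra $\widetilde\N_1$ is generated by $\N_0$ and the second coordinates of the labels. So $E_{\widetilde\N_1}$ agrees with $E_{\N_0}$ on $\N_1$, and the span of $\widetilde\N_1\N_1$ is dense in $\N_2$. If $\Q\not\prec_{\N_1}\N_0$, it follows that some sequence $u_n\in\mathscr U(\Q)$ satisfies $\|E_{\widetilde\N_1}(yu_ny^*)\|_2\to0$. This contradicts the displayed inclusion.
\end{proof}

\begin{theorem}\label{base}
For every automorphism $\theta$ of $\N_1$ there is a unitary $u\in\N_1$ with $u\theta(\N_0)u^*=\N_0$.
\end{theorem}

\begin{proof}
For a finite set $I\subset S\setminus\{1\}$, put $\Pp_I=L^\infty(\prod_{s\in I}V/Ls)\rtimes\Gamma$. These algebras increase, and they generate $p_1\N_0p_1$. Each contains $\Pp_\emptyset=\El(\Gamma)$, which is irreducible in $\N_1$ because $\Gamma$ is icc and acts ergodically. The characters of the torus and the unitaries $u_\gamma$ generate a group which, modulo scalars, is isomorphic to $L^{|I|+1}\rtimes\Lambda$. By (V1) and Lemma \ref{malleable}, $\theta(\Pp_I)\prec_{\N_1}\N_0$.

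Choose $\psi_I:\theta(\Pp_I)\to\N_0$ and an intertwiner $v_I$ as in (I3). Irreducibility gives $v_Iv_I^*=\theta(p_1)$. By \eqref{irr} and (I3), the image of $\psi_I$ intertwines into no $\B_s$. The projection $v_I^*v_I$ commutes with this image, so it lies in $\N_0$ by Lemma \ref{mix}. Hence $v_I^*\theta(\Pp_I)v_I\subseteq\N_0$.

Put $v=v_\emptyset$. The partial isometry $v^*v_I$ intertwines the two embeddings $a\mapsto v^*av$ and $a\mapsto v_I^*av_I$ of $\theta(\Pp_\emptyset)$ into $\N_0$. By \eqref{irr} and Lemma \ref{mix}, $v^*v_I\in\N_0$. Thus $v^*\theta(\Pp_I)v\subseteq\N_0$ for every $I$, and so $v^*\theta(p_1\N_0p_1)v\subseteq\N_0$. Using matrix units in the II$_\infty$ factor $\N_0$, we extend $v^*$ to a unitary $u$ with $u\theta(\N_0)u^*\subseteq\N_0$. Replace $\theta$ by $\operatorname{Ad}u\circ\theta$.

The same argument, applied to $\theta^{-1}$, gives a unitary $y\in\N_1$ with
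\[
y\N_0y^*\subseteq\theta(\N_0)\subseteq\N_0 .
\]
For a nonzero finite projection $q\in\N_0$, the factor $q\N_0q$ is irreducible in $\N_1$. Lemma \ref{mix}, applied to $x=qy^*$, gives $qy^*\in\N_0$. Therefore $y\in\N_0$, and $\theta(\N_0)=\N_0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{lower}, it suffices to show that $\operatorname{mod}(\theta)\in F$ for every automorphism $\theta$ of $\N_1$. By Theorem \ref{base} we may assume that $\theta(\N_0)=\N_0$. Put $\Pp=\theta(\B_1)$.

Let $f\in L^\infty(Z)$ be a non-constant function of the label at the origin. Then $\theta(f)$ commutes with $\Pp$ and does not belong to $\N_0$. By Lemma \ref{mix}, $\Pp\prec_{\N_0}\B_s$ for some $s$. Write $\Q=\B_s$. The same reasoning for $\theta^{-1}$ gives $\Q\prec_{\N_0}\theta(\B_{s'})$ for some $s'$. So the spaces
\[
\mathcal H=\I(\Pp,\Q),\qquad\mathcal K=\I(\Q,\theta(\B_{s'}))
\]
are nonzero.

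We claim that $\mathcal H\mathcal K\ne0$. Let $x\in\mathcal H$ and $y\in\mathcal K$ be nonzero. If $x\Q y=0$, then $xuyy^*u^*x^*=0$ for all $u\in\mathscr U(\Q)$. Averaging over $u$ and using the irreducibility of $\Q$ gives $x=0$, a contradiction. This proves the claim, and Lemma \ref{malnormal} now forces $s'=1$. In the same way $\mathcal K\mathcal H\ne0$. By Lemma \ref{malnormal} again,
\[
\mathcal H\mathcal K\subseteq\Pp,\qquad\mathcal K\mathcal H\subseteq\Q .
\]

The span of $\mathcal K\mathcal H$ is a nonzero ideal of the algebraically simple algebra $\Q$. So $1_\Q=\sum_jy_jx_j$ is a finite sum, with $y_j\in\mathcal K$ and $x_j\in\mathcal H$. Every $x\in\mathcal H$ equals $\sum_j(xy_j)x_j$, whence $\mathcal H\subseteq\sum_j\Pp x_j$. Taking adjoints, we get $\mathcal H^*\subseteq\mathcal K$. Thus $\mathcal H\mathcal H^*\subseteq\Pp$ and $\mathcal H^*\mathcal H\subseteq\Q$.

Multiplying a nonzero $x\in\mathcal H$ by a suitable bounded function of $x^*x$, we obtain a nonzero partial isometry $v\in\mathcal H$. Conjugation by $v$ is an isomorphism of $v^*v\,\Q\,v^*v$ onto $vv^*\,\Pp\,vv^*$. Both $\Pp$ and $\Q$ are isomorphic to $\B_1$, and $\F(\B_1)=\{1\}$. As $\Tr(v^*v)=\Tr(vv^*)$, we conclude that $\Tr(1_\Pp)=\Tr(1_\Q)$. In other words, $\operatorname{mod}(\theta)=|s|^{-d}\in F$.
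\end{proof}

\section{Fundamental Group of Factors Arising from Rigid Extensions}

We return to the action $G\ca X$ of Section \ref{extension}, with $\A=L^\infty(X)$ and $\M=\A\rtimes G$. Put $\N=\A\rtimes L$. By Lemma \ref{free}, $\N$ is an amenable, irreducible, regular subfactor of $\M$, and
\[
\M=\N\rtimes(\Lambda\times\mathbf W).
\]
We first locate the Cartan subalgebra. The point is that $\A$ is already rigid under $\mathbf W$, which commutes with $L$.

\begin{theorem}\label{cartan}
Let $0\neq p\in\A$ be a projection, and let $\theta:\M\to p\M p$ be a $*$-isomorphism. After conjugating $\theta$ by a unitary of $p\M p$, we have
\[
\theta(\A)=\A p\qquad\text{and}\qquad\theta(\N\rtimes\mathbf W)=p(\N\rtimes\mathbf W)p .
\]
\end{theorem}

\begin{proof}
Apply Proposition \ref{pv} to $\theta(\N)$ and to $\theta^{-1}(p\N p)$. It shows that $\theta(\N)$ and $p\N p$ intertwine into each other. The group $\Lambda\times\mathbf W$ is icc, so by (I5) we may assume that $\theta(\N)=p\N p$. Then $\theta$ induces an automorphism of
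\[
\mathscr N_\M(\N)/\mathscr U(\N)\cong\Lambda\times\mathbf W .
\]
By Lemma \ref{aut}, this automorphism preserves $\mathbf W$, which gives the second equality.

Since $L$ commutes with $\mathbf W$, we can write $\N\rtimes\mathbf W=(\A\rtimes\mathbf W)\rtimes L$. Choose positive definite functions $\varphi_k\in c_0(L)$, with values in $[0,1]$ and $\varphi_k(0)=1$, that converge pointwise to $1$. Let $\Phi_k$ be the associated unital completely positive maps:
\[
\Phi_k(au_b)=\varphi_k(b)\,au_b\qquad(a\in\A\rtimes\mathbf W,\ b\in L).
\]
View $\theta$ as a representation of $\mathcal C\rtimes\mathbf W$ in $p(\N\rtimes\mathbf W)p$. The functions
\[
g\mapsto\tau(p)^{-1}\,\tau\big(\Phi_k(\theta(g))\,\theta(g)^*\big)
\]
are positive definite, and they converge pointwise to $1$. By Proposition \ref{rigid}, the convergence is uniform on $\mathcal C$. As $\theta(\mathcal C)\subset\N$, for some $k$ and all $c\in\mathcal C$ we obtain
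\[
\sum_{b\in L}\varphi_k(b)\,\|E_\A(\theta(c)u_b^*)\|_2^2\geq\tfrac34\tau(p).
\]
Hence the Fourier coefficients of $\theta(c)$ over the finite set $\{b:\varphi_k(b)>1/4\}$ have total square norm at least $\tau(p)/2$. The group $\mathcal C$ generates $\A$, so $\theta(\A)\prec_\N\A$.

Both $\theta(\A)$ and $\A p$ are Cartan subalgebras of $p\N p$. By (I4), they are conjugate by a unitary of $p\N p$. Such a conjugation preserves the second equality.
\end{proof}

\begin{proof}[Proof of Theorem A]
Part (i) is Proposition \ref{rigid}. By Lemma \ref{free},
\[
F\subseteq\F(\R(G\ca X))\subseteq\F(\M).
\]
It remains to show that every $t\in\F(\M)$ with $t\leq1$ belongs to $F$. Choose $p=1_U\in L^\infty(Z)\subset\A$ of trace $t$, where $U\subseteq X$ is a union of fibres. Choose an isomorphism $\theta:\M\to p\M p$ as in Theorem \ref{cartan}. For a subgroup $H\leqslant G$, write $\R_H$ for its orbit relation on $X$. Then $\theta$ is induced on $\A$ by a bijection $\phi:X\to U$ that scales the measure by $t$. It carries $\R_G$ onto $\R_G|_U$, and $\R_{L\times\mathbf W}$ onto $\R_{L\times\mathbf W}|_U$.

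\medskip\noindent\emph{Step 1: on a non-null set, $\phi$ respects the $\mathbf W$-orbits.}
For $w\in\mathbf W$, let $c(w,x)\in L$ be the $L$-component of the group element taking $\phi(x)$ to $\phi(wx)$. This is a cocycle of a pmp action of a Kazhdan group with values in $L\cong\mathbb Z^d$. Hence it is a coboundary, by \cite[Theorem 9.1.1]{Zi84} applied to the ergodic components. Write $c(w,x)=b(wx)-b(x)$. On a level set of $b$, the map $\phi$ sends $\mathbf W$-equivalent points to $\mathbf W$-equivalent points.

Since $U$ is $\mathbf W$-invariant, the same argument applies to $\phi^{-1}$. Intersecting level sets, we find non-null sets $U_1\subseteq X$ and $U_2=\phi(U_1)$ such that $\phi$ carries $\R_G|_{U_1}$ onto $\R_G|_{U_2}$, and $\R_{\mathbf W}|_{U_1}$ onto $\R_{\mathbf W}|_{U_2}$.

\medskip\noindent\emph{Step 2: $\phi$ descends to $Z$.}
Let $D_i\subseteq Z$ be the set of those $z$ for which $U_{i,z}=U_i\cap X_z$ is non-null in $X_z$. By Lemma \ref{free}, the sets $U_{i,z}$ are the ergodic components of $\R_{\mathbf W}|_{U_i}$. Therefore $\phi$ induces a nonsingular isomorphism $\bar\phi:D_1\to D_2$, with $\phi(U_{1,z})=U_{2,\bar\phi(z)}$.

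Suppose that $z$ and $\gamma z$ both lie in $D_1$. By ergodicity of $\mathbf W$ on $X_{\gamma z}$, almost every point of $U_{1,z}$ is $G$-equivalent to a point of $U_{1,\gamma z}$. Hence $\bar\phi(\gamma z)\in\Gamma\bar\phi(z)$. By symmetry, $\bar\phi$ is an isomorphism between the restrictions of $\R(\Gamma\ca Z)$ to $D_1$ and to $D_2$. This relation is ergodic, so $\bar\phi$ scales the measure by a constant $t_0$. By Theorem B, $t_0\in F$.

\medskip\noindent\emph{Step 3: the fibres are not rescaled.}
Disintegrate the measure over $Z$. For almost every $z\in D_1$, the map $\phi:U_{1,z}\to U_{2,\bar\phi(z)}$ scales Haar measure by $t/t_0$. It is an isomorphism between restrictions of the orbit relations of two free ergodic pmp actions of $\mathbf W$. Since $0<\beta_4^{(2)}(\mathbf W)<\infty$, Theorem \ref{gab} gives $t/t_0=1$. Thus $t\in F$.
\end{proof}

\begin{proof}[Proof of Corollary C]
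Theorem A gives (a)$\Rightarrow$(c), and (c)$\Rightarrow$(b) is trivial. The implication (b)$\Rightarrow$(a) is the countability theorem for crossed products by icc Kazhdan groups; see \cite{GG88} and \cite[Sections 1 and 6]{PV08}.
\end{proof}

\end{document}
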